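# Shimura varieties with Γ₁(p)-level: the Pappas–Rapoport conjectures and Cohen–Macaulayness

Claude

*Autonomous unpublished manuscript*

**Abstract.** For Shimura varieties of abelian type and odd $p$, we prove that the normalized integral model at pro-$p$ Iwahori level is Cohen–Macaulay. The irreducible components of its special fibre are normal and Cohen–Macaulay. We also prove two conjectures of Pappas and Rapoport. The first is their divisor conjecture for local models, for all groups when $p\ge5$. The second is their conjecture on models of $\Gamma_1(p)$-type, for arbitrary parahorics, whenever the canonical parahoric model and its local model diagram exist.

## 1. Introduction

### 1.1 Setting

Let $G$ be a connected reductive group over $\mathbb Q_p$, let $\mu$ be a minuscule conjugacy class of cocharacters with reflex field $E$, and let $\mathcal G$ be a parahoric model of $G$. We assume throughout:

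**(T)** $p>2$, and $G^{\rm ad}$ is a product of Weil restrictions of tamely ramified groups.

This holds for every $G$ if $p\ge5$, and for every Shimura datum of abelian type if $p=3$.

Put $k=\overline{\mathbb F}_p$ and $O=O_{\breve E}$. Let $\pi$ be a uniformizer of $E$ and $e$ its ramification index. Let $T/\mathbb Z_p$ lift the maximal torus quotient of $\mathcal G_{\mathbb F_p}$, and write $X^*,X_*$ for its geometric character and cocharacter lattices. The Lang isogeny lifts to an étale isogeny $L:T\to T$ with kernel $T(\mathbb F_p)$. Put
$$K_1=\ker\big(\mathcal G(\mathbb Z_p)\to T(\mathbb F_p)\big).$$
If $\mathcal G$ is Iwahori, $K_1$ is the pro-$p$ Iwahori subgroup.

Let $M$ be the local model. The components $Z_\lambda$ of $M_k$ are labelled by rational coweights $\lambda$ (see §2). For $\chi\in X^*_{\mathbb Q}$ put
$$D_\chi=\sum_{Z_\lambda} e\langle\lambda,\chi\rangle Z_\lambda .$$

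We consider Shimura data whose centre has equal $\mathbb Q$-split and $\mathbb R$-split ranks, as in [PR24]. This is automatic for Hodge type. Fix a small level away from $p$. Let ${\rm Sh}_1\to{\rm Sh}$ be the $T(\mathbb F_p)$-cover of Shimura varieties over $E$ with levels $K_1\subset\mathcal G(\mathbb Z_p)$. Let $\mathscr S$ be the canonical integral model of $\rm Sh$, and let $\mathscr S_1$ be its normalization in ${\rm Sh}_1$.

### 1.2 Previous results

Oort–Tate theory gives good models of ${\rm Sh}_1$ for modular curves (Deligne–Rapoport), Hilbert modular varieties (Pappas), and the Drinfeld case (Harris–Taylor, Haines–Rapoport [HR]). Shadrach, Haines–Stroh and Liu extended the construction to other unitary and symplectic cases. Marazza [Ma] showed that the unitary and Siegel models so obtained are almost never normal, and sometimes not flat. He computed the normalization for signature $(1,n-1)$.

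The most general results are those of Pappas and Rapoport [PR26].

* They conjecture that $D_\chi$ is Cartier for $\chi\in X^*$. They prove this when $G$ is tamely ramified and $p\nmid|\pi_1(G_{\rm der})|$.
* They conjecture that ${\rm Sh}_1$ has integral models governed by toric root stacks over $M$. They prove this for tamely ramified PEL data with $\mathcal G$ Iwahori and $p\ne2$, under a further condition on the lattice chain.

Their models can also be non-normal and non-flat. Of $\mathscr S_1$ they write that "there seems no systematic way of analyzing the local structure of the normalization" [PR26, §1.7].

### 1.3 New results

**Theorem A (divisor conjecture).** *For every $\chi\in X^*$, the divisor $D_\chi$ is Cartier. There is a unique pair $(P,s)$, consisting of a $\mathcal G$-equivariant $T$-torsor on $M$ and an invariant section over $M_E$, such that ${\rm div}\,\chi(s)=D_\chi$ for all $\chi$.*

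**Theorem B.** *Suppose that $\mathscr S$ exists and has a scheme-theoretic local model diagram $\mathscr S\to[\mathcal G\backslash M]$ in the sense of* [PR24, Def. 4.9.1]. *Pull $(P,s)$ back to $\mathscr S$. Then there is a $T$-torsor $Q$ on $\mathscr S$ with $L_*Q\cong P$, such that ${\rm Sh}_1$ is the fibre of $Q\to P$ over $s$. Consequently* [PR26, Conj. 1.6.1] *holds, for any parahoric $\mathcal G$.*

The conjecture is recalled in §5. Its formulation presupposes $\mathscr S$ and its local model diagram. The hypothesis of Theorem B is known for the Hodge type data of [DHKZ, Thm. II].

Call a divisor *vertical* if it is supported in the special fibre.

**Theorem C.** *Let $X\to M_O$ be étale and let $D$ be a vertical $\mathbb Q$-Cartier $\mathbb Q$-divisor on $X$. Then $\mathcal O_X(\lfloor D\rfloor)$ is Cohen–Macaulay.*

**Theorem D.** *Let the Shimura datum be of abelian type, let $p>2$, and let $\mathcal G$ be any parahoric. Then $\mathscr S_1$ is Cohen–Macaulay. If $\mathcal G$ is Iwahori, the reduced irreducible components of $\mathscr S_{1,k}$ are normal and Cohen–Macaulay.*

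*The same conclusions hold under the hypothesis of Theorem B. In that case, étale locally on $\mathscr S$,*
$$\mathcal O_{\mathscr S_1}\cong\bigoplus_{\psi\in (L^*)^{-1}X^*/X^*}\mathcal O_M(\lfloor D_\psi\rfloor).\tag{1}$$

For split $T$, the sum is over $\frac1{p-1}X^*/X^*$. The case $D=0$ of Theorem C is the known Cohen–Macaulayness of local models (see [FHLR], [HSY]). We do not treat $p=2$.

For Theorems A and B we replace Oort–Tate theory by a multiplicative form of tilting. Related uses of units modulo principal units occur in work of Heuer and of Witaszek. Theorem C is a mixed characteristic analogue, for local models, of depth theorems of Kollár [Ko] and Patakfalvi–Schwede [PS]. We reduce it to dimension three, where we use the convexity of the coweight polytope and a wall-crossing argument.

## 2. Results used

Let $\mathsf A$ be a maximal $\breve{\mathbb Q}_p$-split torus whose apartment contains the facet of $\mathcal G$. Let $\mathsf H$ be its centralizer, $W_0$ its Weyl group, and $\mathcal I\to\mathcal G$ an Iwahori for an alcove of this apartment. Take $\mu\in X_*(\mathsf H)$ dominant. Let
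$$\Lambda\subset\mathfrak a:=X_*(\mathsf A)_{\mathbb Q}$$
be the set of Galois averages of the elements of $W_0\mu$. Each $\lambda\in\Lambda$ determines a translation $t^\lambda$ in the Iwahori–Weyl group. The natural map $\mathfrak a\to X_{*,\mathbb Q}$ is bijective if $\mathcal G=\mathcal I$.

The set $\Lambda$ lies on a sphere. So no three of its points are collinear, and every subset of $\Lambda$ is the vertex set of its convex hull.

**(M1)** [AGLR] The scheme $M$ is normal, flat and projective over $O_E$, with an action of $\mathcal G$. Its generic fibre is the flag variety of $\mu$, of dimension $d$. Its v-sheaf is the closure of this flag variety in the Beilinson–Drinfeld Grassmannian ${\rm Gr}_{\mathcal G}$. The fibre $M_k$ is reduced and is the canonical deperfection of the admissible locus in the Witt vector affine flag variety. Its components $Z_\lambda$ are the closures of the $\mathcal G_k$-orbits of the $t^\lambda$. There is a proper map $M_{\mathcal I}\to M$ from the Iwahori local model, which is an isomorphism on generic fibres.

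**(M2)** [PR08], [FHLR] If $\mathcal G=\mathcal I$, the orbit closures in $M_k$ are Schubert varieties, ordered by the Bruhat order. They are normal and Cohen–Macaulay, with rational singularities. The scheme $M_k$ has a Frobenius splitting compatible with all of them. In particular, intersections of unions of Schubert varieties are reduced.

**(M3)** [FHLR, Cor. 5.19] Taking degrees on the one-dimensional $\mathcal I$-orbit closures $C\subset M_k$ gives an isomorphism ${\rm Pic}(M_O)\cong\bigoplus_C\mathbb Z$.

**(G)** [Gü] Let $S$ be an integral perfectoid ring, and let $\xi$ generate the kernel of $W(S^\flat)\to S$. Then $\mathcal G$-torsors on ${\rm Spec}\,W(S^\flat)$ are equivalent to families over ${\rm Spd}\,S$ of $\mathcal G$-torsors on $\mathcal Y_{[0,\infty)}$. Isomorphisms over $W(S^\flat)[1/\xi]$ correspond to isomorphisms away from the leg that are meromorphic along it. In particular, $\mathcal G$-shtukas over ${\rm Spd}\,S$ are Breuil–Kisin–Fargues modules with $\mathcal G$-structure.

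**(S)** [PR24] A canonical model $\mathscr S$ is normal and flat. It carries a $\mathcal G$-shtuka $\Phi:\varphi^*\mathcal P\dashrightarrow\mathcal P$ bounded by $\mu$, whose étale realization on $\rm Sh$ is the $\mathcal G(\mathbb Z_p)$-tower of Shimura varieties. For abelian type and $p>2$, the model of [KPZ] is canonical by [DY]. It has a smooth map to $[\mathcal G^{\rm ad,\circ}\backslash M]$ and is étale locally isomorphic to $M$ [KPZ, §1.1].

A *modification* is a meromorphic isomorphism $\alpha:\mathcal P_1\dashrightarrow\mathcal P_0$ of $\mathcal G$-torsors on $\mathcal Y_{[0,\infty)}$ that is bounded by $\mu$. That is, a local trivialization of $\mathcal P_0$ turns it into a point of the v-sheaf of $M$. On $M$ there is a tautological modification with $\mathcal P_0$ trivial. On $\mathscr S$ we take $\alpha=\Phi^{-1}$. The opposite convention would replace $s$ by $s^{-1}$, which only inverts the action of $T(\mathbb F_p)$.

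Besides smoothness, we use only one property of a scheme-theoretic local model diagram. It sends each generic point of the special fibre to the orbit given by the relative position of $\alpha$ there.

## 3. A multiplicative invariant of modifications

Let $R$ be a noetherian normal domain, flat over $O_E^{\rm ur}$ and henselian along $p$. Let $R^+$ be its absolute integral closure. Put
$$\Gamma={\rm Aut}(R^+/R),\qquad J=\sqrt{pR^+},\qquad U=R^+[1/p]^\times/(1+J).$$
The pair $(R^+,J)$ is henselian. So for $n$ prime to $p$, the group $1+J$ is uniquely $n$-divisible. It follows that $U[n]=\mu_n$, on which $\Gamma$ acts trivially.

**Lemma 3.1.** *If $u\in U^\Gamma$, then for some power $q$ of $p$ the class $u^q$ is represented by an element of $R[1/p]^\times$. This element is unique up to $1+\sqrt{pR}$.*

*Proof.* Represent $u$ by an element $a$ of a Galois extension of ${\rm Frac}\,R$ of degree $qn$, with $p\nmid n$. Its norm $b$ satisfies $b/a^{qn}\in1+J$. Write $b/a^{qn}=c^n$ with $c\in1+J$, and put $a'=a^qc$.

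Then $a'^n=b$. For $\gamma\in\Gamma$, the quotient $\gamma(a')/a'$ is therefore $n$-torsion. It also lies in $1+J$, so it equals $1$. By normality, $a'\in R[1/p]^\times$. Uniqueness follows from $J\cap R=\sqrt{pR}$. ∎

The $p$-adic completion $S$ of $R^+$ is integral perfectoid and $p$-torsion free. Choose $\varpi\in S^\flat$ with $\varpi^\sharp=p$, and put $J^\flat=\sqrt{\varpi S^\flat}$. Then $S^\flat/J^\flat=R^+/J$.

The map $U\to S[1/p]^\times/(1+JS)$ is bijective. It is injective because $R^+/p^m=S/p^m$ for all $m$. For surjectivity, suppose $ab=p^m$ in $S$, and approximate $a,b$ modulo $p^{m+1}$ by $a',b'\in R^+$. Then $a'b'\in p^m(1+pR^+)$ and $a'\in a(1+pS)$.

Hence $\sharp$ induces a $\Gamma$-equivariant homomorphism
$$[\,\cdot\,]:T(S^\flat[1/\varpi])=X_*\otimes S^\flat[1/\varpi]^\times\longrightarrow X_*\otimes U.$$
It kills $X_*\otimes(1+J^\flat)$. It commutes with $L$, since $L$ acts through $X_*$. We also write $[\,\cdot\,]$ for the projection from $T(R^+[1/p])$.

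Now let $\alpha$ be a modification over ${\rm Spd}\,\widehat R$. Apply (G), reduce modulo $p$, and push out to $T$. This gives $\Gamma$-equivariant $T$-torsors $Q_0,Q_1$ over $S^\flat$, which $\alpha$ identifies over $S^\flat[1/\varpi]$. By functoriality, their reductions modulo $J^\flat$ come from torsors $\bar Q_0,\bar Q_1$ over the perfect ring $(R/p)_{\rm perf}$.

Suppose we are given sections $\bar\beta_i$ of $\bar Q_i$. Lift them to sections $\beta_i$ of $Q_i$, using that $(S^\flat,J^\flat)$ is henselian. Write
$$\alpha(\beta_1)=\beta_0\tau,\qquad \tau\in T(S^\flat[1/\varpi]).$$
The class $[\tau]$ does not depend on the lifts. Since $\gamma\beta_i$ is another lift of $\bar\beta_i$, this class is $\Gamma$-invariant. Lemma 3.1 gives a power $q$ of $p$ and
$$s_0\in T(R[1/p])\quad\text{with}\quad[s_0]=[\tau]^q.\tag{2}$$
For given $q$, the element $s_0$ is unique modulo $X_*\otimes(1+\sqrt{pR})$, and its class is functorial in $R$.

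**Proposition 3.2.** *Let $\eta$ be a generic point of ${\rm Spec}\,R/p$, with valuation $v$. If $\alpha$ has relative position $t^\lambda$ at $\eta$, then*
$$v(\chi(s_0))=q\,v(p)\langle\lambda,\chi\rangle\qquad(\chi\in X^*).$$

*Proof.* Extend $v$ to ${\rm Frac}\,R^+$ and complete. This gives an algebraically closed field $C$ and a map $S\to O_C$. After trivializing both $\mathcal G$-torsors over $A_{\inf}=W(O_C^\flat)$, the map $\alpha$ becomes an element $g\in\mathcal G(A_{\inf}[1/\xi])$. We must show that its image in $T(C^\flat)$ has valuation $v(p)\lambda$. This valuation depends only on the double coset of $g$ under $\mathcal G(A_{\inf})$.

We first construct a standard element. Let $F\subset C$ be a finite Galois extension of $\breve{\mathbb Q}_p$ that contains $E$ and splits $\mathsf H$, with uniformizer $\pi_F$. Choose $\mu'\in W_0\mu$ with average $\lambda$. The norm of $\mu'$ extends, through the connected Néron model of $\mathsf H$, to a homomorphism
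$$\nu:{\rm Res}_{O_F/W(k)}\mathbb G_m\to\mathcal G.$$
The element $\pi_F-[\pi_F^\flat]$ of $O_F\otimes_{W(k)}A_{\inf}$ has norm generating $(\xi)$. So we can put
$$g_\lambda=\nu(\pi_F-[\pi_F^\flat])\in\mathcal G(A_{\inf}[1/\xi]).$$
This element defines the point $\mu'(\xi)$ of $M(C)$, which comes from a section $x_\lambda\in M(O_F)$. Its specialization is $\nu(\pi_F)=t^\lambda$.

Modulo $p$, the source of $\nu$ is the product of $\mathbb G_m$ and a unipotent group. The map to $T_k$ kills the unipotent factor, and on $\mathbb G_m$ it is the cocharacter $[F:\breve{\mathbb Q}_p]\lambda$. The $\mathbb G_m$-component of our element is $-\pi_F^\flat$. So the image of $g_\lambda$ in $T(C^\flat)$ has valuation $v(p)\lambda$.

It remains to compare $g$ with $g_\lambda$. The $C$-point defined by $g$ extends to $x\in M(O_C)$. Since ${\rm Gr}_{\mathcal G}$ is separated, $x$ and $g$ define the same map on ${\rm Spd}\,O_C$. By hypothesis, $x$ therefore specializes into the orbit of $t^\lambda$.

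Consider the orbit map $\mathcal G_{O_F}\to M_{O_F}$ of $x_\lambda$. On each fibre it maps onto an open orbit in a reduced scheme, so it is flat by the fibrewise criterion. Its pullback along $x$ is faithfully flat and finitely presented over $O_C$, and hence has a section. Thus $x=hx_\lambda$ with $h\in\mathcal G(O_C)$.

Lift $h$ to $\tilde h\in\mathcal G(A_{\inf})$. As $\mu$ is minuscule, $G(B_{\rm dR}^+)$ acts on $M(C)$ through $G(C)$. Therefore
$$g_\lambda^{-1}\tilde h^{-1}g\in\mathcal G(A_{\inf}[1/\xi])\cap\mathcal G(B^+_{\rm dR})=\mathcal G(A_{\inf}).\qquad∎$$

## 4. Proof of Theorem A

For the tautological modification, $\bar Q_1$ is the standard $T$-torsor on the affine flag variety, restricted to $M_k^{\rm perf}$. Let $\mathcal L_\chi$ be the line bundle attached to it by $\chi\in X^*$.

**Proposition 4.1.** *There is a power $q$ of $p$ such that, for all $\chi\in X^*$, the divisor $qD_\chi$ is Cartier and*
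$$\mathcal O(-qD_\chi)|_{M_k^{\rm perf}}\cong\mathcal L_\chi^{\,q}.$$

*Proof.* Cover the special fibre by finitely many affine opens of $M_O$ over which $\bar Q_1$ has a section $\bar\beta_1$. Apply §3 to the connected components of their henselizations along $p$. As $M_k$ is reduced, $v(p)=e$ at its generic points. Proposition 3.2 gives ${\rm div}\,\chi(s_0)=qD_\chi$, so $qD_\chi$ is Cartier.

Replacing $\bar\beta_1$ by $\bar\beta_1a$ multiplies $s_0$ by a unit with reduction $a^q$. So the assignments $\bar\beta_1\mapsto\chi(s_0)$ glue to the stated isomorphism. ∎

Each curve $C$ in (M3) is the flag variety of a reductive group of semisimple rank one. The degree of $\mathcal L_\chi$ on it is, up to sign, the pairing of $\chi$ with a coroot, hence an integer. By (M3), $\mathcal O(qD_\chi)\cong\mathcal N^q$ for a line bundle $\mathcal N$ on $M_O$.

The Picard group of the generic fibre is torsion free, so $\mathcal N$ is trivial there. Thus $\mathcal N=\mathcal O(D')$ with $D'$ vertical and Cartier. Now $q(D'-D_\chi)$ is the divisor of a unit on the generic fibre, that is, of a constant. So $D'-D_\chi=c\,{\rm div}(\pi)$ with $c\in\mathbb Q$.

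Since $\mu$ is defined over $\breve E$, we have $e\lambda\in X_*(\mathsf A)$, so $D_\chi$ has integer coefficients. Hence $c\in\mathbb Z$, and $D_\chi$ is Cartier.

The homomorphism $\chi\mapsto D_\chi$ is Galois equivariant. Such a homomorphism to vertical Cartier divisors is the same as a $T$-torsor with a section over the generic fibre. This gives $(P,s)$. It is $\mathcal G$-equivariant because $\mathcal G$ is smooth with connected fibres and so preserves each $Z_\lambda$. ∎

## 5. Proof of Theorem B

The following statement takes the place of Oort–Tate theory. It needs no local model diagram.

**Proposition 5.1.** *Let $R$ be the strict henselization of a canonical model $\mathscr S$ at a closed point of its special fibre. Over $R[1/p]$, the torsor ${\rm Sh}_1$ is isomorphic to $L^{-1}(s_0)$. Here $s_0$ is as in (2), with $q\equiv1\pmod{|T(\mathbb F_p)|}$.*

*Proof.* The order of $T(\mathbb F_p)$ is prime to $p$, so we can enlarge $q$ to satisfy the congruence. We have $Q_0=\varphi^*Q_1$. Choose $\bar\beta_1$ and $\beta_1$ as in §3, and take $\beta_0=\varphi^*\beta_1$.

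The torsor ${\rm Sh}_1$ has a section $\ell$ over $R^+[1/p]$. Write $\gamma\ell=\ell\rho(\gamma)$, where $\rho:\Gamma\to T(\mathbb F_p)$ is the monodromy character. By (S), $\ell$ gives a $\Phi$-fixed section $\beta_1x$ of $Q_1$ over $S^\flat[1/\varpi]$. Being fixed means $\tau x=\varphi(x)$, that is, $L(x)=\tau$. Since $\gamma\beta_1\equiv\beta_1$ modulo $J^\flat$, we obtain
$$L[x]=[\tau],\qquad \gamma[x]=[x]\rho(\gamma).$$

Choose $y\in T(R^+[1/p])$ with $L(y)=s_0$. Then $[y][x]^{-q}$ is killed by $L$. It is therefore torsion of order prime to $p$, and so is fixed by $\Gamma$. As $T(\mathbb F_p)$ injects into $X_*\otimes U$, we get
$$\gamma(y)/y=\rho(\gamma)^q=\rho(\gamma).$$
The two torsors thus have the same monodromy character. ∎

Now assume the hypothesis of Theorem B. Trivialize $P$ over $R$, so that $s\in T(R[1/p])$. By Proposition 3.2, $s_0$ and $s^q$ have the same divisors. Hence $s_0/s^q\in T(R)=L(T(R))$. Using the congruence on $q$ again,
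$${\rm Sh}_1|_{R[1/p]}\cong L^{-1}(s).\tag{3}$$

For $X$ étale over $\mathscr S$, call $(Q,\iota,j)$ a *solution* if $Q$ is a $T$-torsor on $X$, $\iota:L_*Q\cong P$, and $j$ is an isomorphism of $T(\mathbb F_p)$-torsors from the fibre over $s$ to ${\rm Sh}_1|_{X_E}$.

Any two solutions are uniquely isomorphic. Indeed, the isomorphisms between the two pairs $(Q,\iota)$ form a $T(\mathbb F_p)$-torsor on $X$. The maps $j$ single out a section of this torsor over $X_E$, and it extends uniquely because $X$ is normal.

On the generic fibre, ${\rm Sh}_1\times^{T(\mathbb F_p)}T$ is a solution. By (3) and spreading out, the trivial torsor is a solution on an étale neighbourhood of each closed point of the special fibre. By uniqueness, these glue to a solution on $\mathscr S$. This proves the first assertion.

We now deduce the conjecture, following the reduction in [PR26, §1.8]. Let $T\subset Y$ be an affine toric embedding over $O_E$ whose monoid of characters pairs non-negatively with $\Lambda$. Let $L:\tilde Y\to Y$ be its normalization in the Lang cover. Then $s$ extends to a section of $P\times^TY$, giving a map $\mathscr S\to[T\backslash Y]$.

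The conjecture asks for a model $\mathscr S_{1,Y}\to\mathscr S$ of ${\rm Sh}_1$ with an action of $T(\mathbb F_p)$. It must be equivariant for the prime-to-$p$ Hecke action, have scheme quotient $\mathscr S$, and satisfy
$$[T(\mathbb F_p)\backslash\mathscr S_{1,Y}]\cong\mathscr S\times_{[T\backslash Y]}[T\backslash\tilde Y].\tag{4}$$

Define $\mathscr S_{1,Y}$ as the preimage of $s$ under $Q\times^T\tilde Y\to P\times^TY$. Its generic fibre is ${\rm Sh}_1$. Its quotient is $\mathscr S$, because $T(\mathbb F_p)\backslash\tilde Y=Y$ and quotients by groups of invertible order commute with base change. Hecke equivariance follows from the uniqueness of solutions.

Finally, a point of the right side of (4) is a pair $(Q',\iota')$ together with a lift of $s$ to $Q'\times^T\tilde Y$. The scheme $\mathscr S_{1,Y}$ classifies such data together with an isomorphism $(Q',\iota')\cong(Q,\iota)$. These isomorphisms form a $T(\mathbb F_p)$-torsor, which proves (4). ∎

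## 6. Proof of Theorem C

In §§6.1–6.4, $\mathcal G$ is Iwahori. We write MCM for maximal Cohen–Macaulay.

### 6.1 Restriction to components

Let $X\to M_O$ be étale, let $x\in X_k$ be any point, and put $A=\mathcal O_{X,x}$. By normality, each Schubert variety through the image of $x$ pulls back to an irreducible normal subscheme of ${\rm Spec}\,A$. So the components $Z_i={\rm Spec}\,B_i$ $(1\le i\le n)$ of ${\rm Spec}\,A/\pi$ have distinct labels $\lambda_i\in\Lambda$. The Frobenius splitting of (M2) induces a splitting $\sigma$ of each $B_i$.

Let $V$ be the $\mathbb Q$-vector space of $\mathbb Q$-Cartier divisors $D=\sum d_iZ_i$ on ${\rm Spec}\,A$. By Proposition 4.1,
$$\sum_i\ell(\lambda_i)Z_i\in V\quad\text{for every affine function }\ell:\mathfrak a\to\mathbb Q.\tag{5}$$

For a normal domain $B$ and a $\mathbb Q$-divisor $\Delta$, write
$$B(\Delta)=\{f:{\rm div}f+\Delta\ge0\}\cup\{0\}.$$
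For $D\in V$, put $D^{(i)}=D-d_i\,{\rm div}(\pi)$. Write $bD^{(i)}={\rm div}(z)$ with $b>0$, and put $\Delta_i=\frac1b{\rm div}(z|_{Z_i})$. If $f\in A(D^{(i)})$, then $f^bz\in A$. So restriction defines a map
$$r_i(D):A(D^{(i)})\longrightarrow N_i(D):=B_i(\Delta_i).$$

**Theorem 6.1.** *For every $D\in V$, the maps $r_i(D)$ are surjective, each $N_i(D)$ is MCM over $B_i$, and $A(D)$ is MCM over $A$.*

We first compute $\Delta_i$. A prime divisor $Y$ of $Z_i$ that lies in another component $Z_j$ is a Schubert divisor. It is indexed by an element
$$w=\rho\, t^{\lambda_i}=\rho'\,t^{\lambda_j},$$
where $\rho,\rho'$ are affine reflections. So the linear part of $w$ is a reflection, and $\lambda_i-\lambda_j$ lies on its $(-1)$-eigenline. Since no three points of $\Lambda$ are collinear, $Y$ lies in no third component.

At the generic point of $Y$, the two components are regular and have reduced intersection. The special fibre is therefore a node. By the deformation theory of nodes and normality, the completed local ring of $X$ there is
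$$O'[[u,v]]/(uv-\pi^{m_Y}),\qquad {\rm div}(u)=m_YZ_j,\tag{6}$$
where $O'$ is a discrete valuation ring with uniformizer $\pi$ and $m_Y\ge1$. Hence
$$\text{the coefficient of }Y\text{ in }\Delta_i\text{ is }(d_j-d_i)/m_Y.\tag{7}$$
Prime divisors lying in no other component have coefficient zero.

Call $D$ *generic* if $d_i-d_j\notin\mathbb Z$ for all $i\ne j$. By (5), the excluded loci form a locally finite arrangement of hyperplanes in $V_{\mathbb R}$. By (7), the map $r_i(D)$ is constant on each chamber.

It suffices to prove Theorem 6.1 for generic $D$. For the assertion about $A(D)$, add a small positive multiple of ${\rm div}(\pi)$ and then perturb. For the assertions about $r_i(D)$ and $N_i(D)$, add a small $D'\in V$ with $d'_j>d'_i$ for all $j\ne i$. This changes neither the source nor the target of $r_i(D)$. Such $D'$ form a nonempty open cone by (5), since $\lambda_i$ is a vertex.

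### 6.2 Reduction to surjectivity

Let $D$ be generic. Extend $\sigma$ to ${\rm Frac}\,B_i$ by the rule $\sigma(f^pg)=f\sigma(g)$. It preserves every localization of $B_i$. Compatibility with a Schubert divisor $Y$ gives
$$v_Y(\sigma^af)\ge v_Y(f)/p^a.\tag{8}$$

Move $D$ within its chamber so that $qD$ is Cartier for some $q=p^a$. By (8), the map
$$B_i(\Delta_i)\longrightarrow\varphi^a_*B_i(q\Delta_i)\cong\varphi^a_*B_i,\qquad f\mapsto f^q,\tag{9}$$
is split by $\sigma^a$. Since $B_i$ is Cohen–Macaulay, $N_i(D)$ is MCM.

The modules $A(D-t\,{\rm div}(\pi))$, for $0\le t\le1$, decrease from $A(D)$ to $\pi A(D)$. There is one jump for each $i$, just after the fractional part of $d_i$, and these values are distinct. Multiplication by a power of $\pi$ identifies the $i$-th jump with $A(D^{(i)})/\ker r_i(D)$. Thus
$$A(D)/\pi\ \text{ has a filtration with graded pieces }\ {\rm im}\,r_i(D)\quad(1\le i\le n).\tag{10}$$

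So if all $r_i(D)$ are surjective, $A(D)$ is MCM. We prove surjectivity by induction on $\dim A$.

### 6.3 Dimensions other than three

Suppose $\dim A\le2$. If $n=1$, then $D^{(1)}=0$ and there is nothing to prove. Otherwise $\widehat A$ is the ring (6). The completed target is generated by $u^{-\lfloor(d_j-d_i)/m_Y\rfloor}$, which lies in the completed source.

Suppose $\dim A\ge4$. Put $N=A(D)$, and write $H^j$ for local cohomology at the maximal ideal. By induction, the cokernels $C_i$ of the $r_i(D)$ have finite length, and $N$ is MCM on the punctured spectrum. Each $N_i(D)$ has depth at least $3$, so
$$H^0({\rm im}\,r_i)=0,\qquad H^1({\rm im}\,r_i)=C_i,\qquad H^2({\rm im}\,r_i)=0.$$
By (10), $H^2(N/\pi)=0$, and $H^1(N/\pi)$ is an iterated extension of all the $C_i$.

The first fact shows that $\pi$ is surjective on $H^2(N)$. This module has finite length by local duality, so it vanishes. Also $H^1(N)=0$, because $N$ is reflexive. Hence $H^1(N/\pi)=0$, and every $C_i$ is zero.

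### 6.4 Dimension three

Suppose first that $x$ maps into an orbit of codimension at most one in $M_k$. Then $n\le2$, so by (5) the divisor $D$ comes from $M_O$. The cokernel of the corresponding restriction map of sheaves on $M_O$ has $\mathcal G(k)$-stable support. By §6.3, this support misses the orbits of codimension at most one. So $r_i(D)$ is surjective.

We may therefore assume that $x$ maps to the generic point of an orbit of codimension two. A Bruhat interval of length two has exactly two interior elements. So each surface $Z_i$ contains exactly two Schubert divisors, and both are regular curves.

**Step 1: surjectivity holds in one chamber.**

Form the *dual graph* on $\{1,\dots,n\}$, joining $i$ and $j$ when $Z_i\cap Z_j$ contains a curve. Every vertex has valence at most two.

The ring $\widehat A$ is a complete local domain of dimension three. By Grothendieck's connectedness theorem [SGA2, XIII 2.1], the punctured spectrum of $A/f$ is connected for every nonunit $f$. So the support of any nonzero effective element of $V$ spans a connected subgraph. In particular, the dual graph is a path or a cycle.

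We claim that there is an affine function $\ell$, injective on the $\lambda_i$, with only one local minimum on the dual graph. This is clear for $n\le2$.

For $n\ge3$, let $\Pi$ be the convex hull of the $\lambda_i$, so that $\dim\Pi\ge2$. Given an edge $[\lambda_a,\lambda_b]$ of $\Pi$, choose an affine function that is nonnegative on $\Pi$ and vanishes there exactly on this edge. By (5), deleting $a$ and $b$ leaves the dual graph connected. So either $a$ and $b$ are adjacent, or the graph is a path with ends $a$ and $b$.

Choose $\ell$ injective on the vertices. If the graph is a path, also require that $\ell$ be maximal at one end. Every nonminimal vertex has a descending edge in $\Pi$. The maximal vertex has at least two, and the only edge of $\Pi$ that can be missing from the dual graph starts there. So every nonminimal vertex has a descending edge in the dual graph. This proves the claim.

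Take $D=\varepsilon\sum\ell(\lambda_i)Z_i$ with $\varepsilon>0$ small. Then $A(D^{(i)})$ is the ideal of
$$W_i=\bigcup_{d_j<d_i}Z_j.$$
Its image in $B_i$ is the ideal of $W_i\cap Z_i$, which is reduced by (M2). By (7), $N_i(D)$ is the ideal of the union of the curves in $W_i\cap Z_i$. By the claim, either $W_i$ is empty or $W_i\cap Z_i$ contains a curve. As $Z_i$ is local of dimension two, the two ideals agree.

**Step 2: a lifting lemma.**

**Lemma 6.2.** *Let $B=B_i$, and let $Y_1,Y_2$ be its Schubert curves, with prime ideals $\mathfrak p_1,\mathfrak p_2$ and valuations $v_1,v_2$. Let $\Delta=a_1Y_1+a_2Y_2$ with $a_1\in\mathbb Z$, and let $b\Delta={\rm div}(z)$. Suppose that $v_1(f_0)=-a_1$, and that the residue $\bar u$ of $f_0^bz$ along $Y_1$ lies in $B/\mathfrak p_1$.*

*Then there is $f\in B(\Delta)$ with $v_1(f/f_0-1)>0$. If $\bar u$ is a nonunit, one can also arrange $v_2(f)>-a_2$.*

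*Proof.* The ring $B$ has a rational singularity, so $Y_2$ is $\mathbb Q$-Cartier [Li, Prop. 17.1]. Its complement is thus the spectrum of a Dedekind domain. By approximation, we may assume that $f_0$ has no poles outside $Y_1\cup Y_2$.

Lift $\bar u$ to $u\in B$. If $\bar u$ is a nonunit, choose $u\in\mathfrak p_2$. This is possible because $\mathfrak p_1+\mathfrak p_2$ is the maximal ideal, by (M2).

For $q=p^a$, write $q=cb+r$ with $0\le r<b$, and put
$$f=\sigma^a\big(f_0^{\,r}(u/z)^c\big).$$
The argument of $\sigma^a$ lies in $f_0^q(1+\mathfrak p_1B_{\mathfrak p_1})$, so $f\in f_0(1+\mathfrak p_1B_{\mathfrak p_1})$. Also $f$ has no poles outside $Y_1\cup Y_2$. By (8),
$$v_2(f)\ge\frac{r\,v_2(f_0)+c\,(v_2(u)-ba_2)}{q}.$$
The right side tends to $-a_2+v_2(u)/b$ as $q\to\infty$. Since $v_2(f)$ is an integer, $v_2(f)\ge-a_2+v_2(u)/b$ for large $q$. ∎

**Step 3: surjectivity crosses walls.**

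Let $D^+$ and $D^-$ lie in adjacent chambers, and suppose that all $r_i(D^+)$ are surjective. Let $D$ be a rational point of the common wall that lies on no other hyperplane.

If $d_i-d_j$ and $d_i-d_l$ were both integers for distinct $i,j,l$, these two linear forms on $V$ would be proportional. By (5), the points $\lambda_i,\lambda_j,\lambda_l$ would be collinear, which is impossible. So the pairs $\{i,j\}$ with $d_i-d_j\in\mathbb Z$ are disjoint. For an index $i$ in no such pair, $r_i(D^+)=r_i(D^-)$.

Consider one pair, say $\{1,2\}$. Subtracting a multiple of ${\rm div}(\pi)$, assume $d_1=0$ and $d_2=a\in\mathbb Z$. Order the pair so that $d_2^+-d_1^+>a$. Put $N=A(D)$ and $N_i=N_i(D)$, and define $\rho_i:N\to N_i$ by
$$\rho_1(f)=f|_{Z_1},\qquad\rho_2(f)=(\pi^af)|_{Z_2}.$$
Let $\mathcal C$ be the set of curves $Y\subset Z_1\cap Z_2$ with $m_Y\mid a$. It has at most two elements. Put $N_i'=B_i(\Delta_i-\sum_{Y\in\mathcal C}Y)$. By (7), the four restriction maps are as follows.

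| | $r_1$ | $r_2$ |
|---|---|---|
| $D^+$ | $\rho_1:N\to N_1$ | $\rho_2:\ker\rho_1\to N_2'$ |
| $D^-$ | $\rho_1:\ker\rho_2\to N_1'$ | $\rho_2:N\to N_2$ |

By (6), $N$ is invertible at the generic point of each $Y\in\mathcal C$, and $\rho_i$ identifies $N\otimes\kappa(Y)$ with $N_i\otimes\kappa(Y)$. So both modules $\bar N_i=N_i/N_i'$ embed in
$$H=\bigoplus_{Y\in\mathcal C}N\otimes\kappa(Y),$$
compatibly with the maps from $N$.

Surjectivity in the first row implies that $N\to N_1\times_HN_2$ is surjective, and that $\bar N_1\subset\bar N_2$. The first fact shows that $r_1(D^-)$ is surjective. It also shows that $r_2(D^-)$ is surjective provided $\bar N_2\subset\bar N_1$. We now prove this inclusion.

Write $bD={\rm div}(z)$. For $h\in N\otimes\kappa(Y)$, the element $h^bz$ lies in $\kappa(Y)$. Let ${\rm ord}(h)$ be its order at $x$ on the regular curve $Y$, with ${\rm ord}(0)=\infty$.

If $(h_Y)\in\bar N_2$, then the $h_Y^bz$ are restrictions of a single element of $B_2$. So all ${\rm ord}(h_Y)$ are nonnegative, and if one is positive then all are.

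By Lemma 6.2 for $B_1$, any $h_Y$ with ${\rm ord}(h_Y)\ge0$ is the $Y$-component of an element of $\bar N_1$. If ${\rm ord}(h_Y)>0$, this element can be chosen with its other component zero.

This settles the case $|\mathcal C|\le1$. If $|\mathcal C|=2$ and $h\in\bar N_2$, subtract an element of $\bar N_1\subset\bar N_2$ to make the first component zero. The second component then has positive order, so the difference lies in $\bar N_1$.

Any two chambers are joined by a sequence of adjacent chambers. So Steps 1 and 3 complete the induction, and Theorem 6.1 is proved. ∎

### 6.5 Arbitrary parahorics

Now let $\mathcal G$ be arbitrary, with $X$ affine and $D$ as in Theorem C. We use a form of Kempf's pushforward argument. Put
$$f:X'=X\times_MM_{\mathcal I}\to X,\qquad\mathcal N=\mathcal O_{X'}(\lfloor f^*D\rfloor).$$
Locally $bD={\rm div}(z)$, and a function $g^bz$ is regular on $X'$ exactly when it is regular on $X$. So $f_*\mathcal N=\mathcal O_X(\lfloor D\rfloor)$.

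Up to perfection, the fibres of $f$ over closed points of $X_k$ embed in the flag variety of the reductive quotient of $\mathcal G_k$. There the Iwahori bundles $\mathcal L_\chi$ are the usual homogeneous line bundles. By Proposition 4.1 for $\mathcal I$, some $D_\chi$ is therefore $f$-ample.

Add a small positive multiple of ${\rm div}(\pi)$ to $f^*D$, then a smaller multiple of $\pm D_\chi$, and then perturb. This gives vertical divisors $D^\pm$ on $X'$ such that:

* $\lfloor D^\pm\rfloor=\lfloor f^*D\rfloor$;
* $D^\pm$ is generic at every point and has a $p$-power multiple that is Cartier;
* $D^+$ and $-D^-$ are $f$-ample.

By Theorem 6.1, (9) and (10), each sign gives a finite filtration of $\mathcal N/\pi$. For all large $a$, each graded piece is a direct summand of a sum of sheaves
$$\varphi^a_*\big(\mathcal O(p^aD^\pm)|_Z\big),$$
where $Z$ runs over components of $X'_k$.

With the sign $+$, Serre vanishing gives $R^jf_*(\mathcal N/\pi)=0$ for $j>0$. For $j>0$, the coherent sheaf $R^jf_*\mathcal N$ is then $\pi$-divisible and killed by a power of $\pi$, so it vanishes. Therefore
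$$(f_*\mathcal N)/\pi=Rf_*(\mathcal N/\pi).$$

With the sign $-$, let $x\in X_k$ be closed. Each $Z$ is Cohen–Macaulay of dimension $d$. By Grothendieck duality, $H^j_x\big(Rf_*\mathcal O(p^aD^-)|_Z\big)$ is Matlis dual to the completed stalk of
$$R^{d-j}f_*\big(\omega_Z\otimes\mathcal O(-p^aD^-)\big).$$
By Serre vanishing, this is zero for $j<d$ and large $a$. So $(f_*\mathcal N)/\pi$ has depth $d$ at $x$. This proves Theorem C. ∎

## 7. Proof of Theorem D

The assertions can be checked after base change to $O$, and étale locally near closed points of the special fibre. By (S) and Proposition 5.1, we may replace $\mathscr S$ by an affine scheme ${\rm Spec}\,A$ étale over $M_O$, and ${\rm Sh}_1$ by $L^{-1}(s_0)$ with $s_0\in T(A[1/p])$.

The coordinate ring of this torsor is
$$\bigoplus_{\chi\in X^*/L^*X^*}A[1/p]\,z^\chi,\qquad z^{L^*\psi}=\psi(s_0).$$
Let $m=|T(\mathbb F_p)|$. Then $z^{m\chi}\in A[1/p]^\times$, so $D(\chi)=\frac1m{\rm div}(z^{m\chi})$ is vertical and $\mathbb Q$-Cartier.

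The normalization $A_1$ of $A$ in this ring is stable under $T(\mathbb F_p)$. It is therefore graded, because $m$ is invertible. An element $fz^\chi$ is integral exactly when its $m$-th power lies in $A$. Hence
$$A_1=\bigoplus_\chi A(D(\chi))\,z^\chi .$$
By Theorem C, $A_1$ is Cohen–Macaulay. Under the hypothesis of Theorem B, (3) lets us use $s$ in place of $s_0$, which gives (1).

Now let $\mathcal G$ be Iwahori. The components of $\mathscr S_k$ are normal, by the local model diagram. It suffices to show that their reduced preimages are normal and Cohen–Macaulay.

Localize $A$ and use the notation of §6.1. Let $d_i$ be the coefficient of $Z_i$ in $D(\chi)$. The ideal of the reduced preimage of $Z_i$ is graded. It contains $fz^\chi\in A_1$ exactly when $v_{Z_i}(f)+d_i>0$. By the surjectivity in Theorem 6.1, the quotient ring is
$$\bigoplus_{\chi:\ d_i\in\mathbb Z}N_i(D(\chi))\cdot\overline{\pi^{-d_i}z^\chi}.$$
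It is Cohen–Macaulay by Theorem 6.1.

Its normalization is again graded. For $h\in{\rm Frac}\,B_i$, the element $h\,\overline{\pi^{-d_i}z^\chi}$ is integral exactly when its $m$-th power lies in $B_i$. This says that $h\in N_i(D(\chi))$. So the ring is normal. ∎

**Example: the Siegel case.** In genus $g$, let $a_i,b_i$ $(1\le i\le g)$ be the Oort–Tate parameters. The components of the Iwahori special fibre are indexed by $\epsilon\in\{0,1\}^g$, with ${\rm div}(a_i)=\sum\epsilon_iZ_\epsilon$ and ${\rm div}(a_ib_i)={\rm div}(p)$. The Haines–Stroh model is given by
$$u_i^{p-1}=a_i,\qquad v_i^{p-1}=b_i,\qquad u_iv_i=u_1v_1.$$
Marazza [Ma, §3.3] asks whether its flat closure is normal. It is not, for any $g\ge2$ and any odd $p$.

Indeed, the labels $(1,0,0,\dots,0)$ and $(0,1,0,\dots,0)$ are exchanged by a simple reflection, so the two components share a divisor. Over its generic point, the Haines–Stroh model has $(p-1)^{g-2}$ geometric points. But $a_2/b_1,a_3,\dots,a_g$ are units there. So $\mathscr S_1$ dominates the étale cover of degree $(p-1)^{g-1}$ generated by $u_2/v_1,u_3,\dots,u_g$. The flat closure therefore differs from its normalization $\mathscr S_1$, which is Cohen–Macaulay and is described by (1).
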